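\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmIntr}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Embeddings of affine $d$-folds in $\A^{2d+1}$]{The classification of embeddings of a smooth affine $d$-fold in affine $(2d+1)$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth affine variety of dimension $d\ge 5$ over an algebraically closed field of characteristic zero. We define an abelian group $H(X)$, generated by pairs of points of $X$ labelled with nonzero scalars, with relations given by tame symbols on curves. We prove that the closed embeddings $X\to\A^{2d+1}$, taken up to automorphisms of Jacobian one, form a principal homogeneous space under $H(X)$. This gives a complete classification up to arbitrary automorphisms and a criterion for extending automorphisms of $X$. It also shows that equivalent embeddings are always tamely equivalent.
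\end{abstract}

\maketitle

\section{Introduction.}

The main general fact about closed embeddings of affine varieties is the uniqueness theorem of Kaliman, Nori and Srinivas \cite{Kal,Sri} (see also \cite{Jel}): two closed embeddings of a smooth affine variety $X$ of dimension $d$ in $\A^n$ differ by a tame automorphism as soon as $n\ge 2d+2$. On the other hand, a general projection embeds every such $X$ in $\A^{2d+1}$. This leaves one dimension in which embeddings always exist and remain to be classified.

Uniqueness does fail there. Fedorov \cite{Fed} recently attached a higher Chow class to an embedding. He deduced that a smooth complex affine $d$-fold with $CH_0(X)\otimes\mathbb{Q}\neq 0$ has uncountably many inequivalent embeddings in $\A^{2d+1}$. In topology the first dimension below the range of uniqueness is well understood: embeddings are classified by counting the double points of a homotopy between them, see Haefliger and Hirsch \cite{HH}.

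In this paper we solve the algebraic classification problem for $d\ge 5$. A general polynomial homotopy $F_s$ between two embeddings $f=F_0$ and $g=F_1$ has finitely many double points $F_s(x)=F_s(y)$. We record each of them as $\{x,y\}\otimes\frac{s-1}{s}$ and let $D(f,g)$ be their sum in the group
\[
H(X)=\Big(\bigoplus_{\{x,y\}\subset X}k^\times\Big)\Big/\big(\text{tame symbols on curves of pairs}\big).
\]
The relations are described in Definition~\ref{def_H}. They involve a condition at the places where one point of a pair leaves $X$ and the other does not; this condition reflects the properness of the embeddings. The group depends only on $X$.

\begin{thmIntr}
Let $X$ be a smooth irreducible affine variety of dimension $d\ge5$ over an algebraically closed field $k$ of characteristic zero. For closed embeddings $f,g\colon X\to\A^{2d+1}$ the following are equivalent:
\begin{enumerate}
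\item $f$ and $g$ differ by a product of elementary automorphisms;
\item $f$ and $g$ differ by an automorphism of Jacobian one;
\item $D(f,g)=0$.
\end{enumerate}
For a fixed $f$, every element of $H(X)$ is of the form $D(f,g)$.
\end{thmIntr}

\noindent This is Theorem~\ref{thm_main} in section~7. Rescaling one coordinate defines a homomorphism $\nu\colon k^\times\to H(X)$, and we obtain the following answer for the full automorphism group (Corollary~\ref{cor_full}).

\begin{thmIntr}
The closed embeddings $X\to\A^{2d+1}$ modulo $\operatorname{Aut}(\A^{2d+1})$ form a principal homogeneous space under $H(X)/\nu(k^\times)$.
\end{thmIntr}

Sections 2 and 3 contain the preliminaries and the construction of $D(f,g)$. The main task is to produce an automorphism when this class vanishes, since one cannot integrate vector fields as in topology.

In sections 4 and 5 we replace the coordinates one at a time, as in \cite{Kal,Sri}. When all but three coordinates are fixed, an embedding amounts to a unimodular row of length three, twisted by a line bundle, on the surface of double points of the fixed coordinates. Working on the double locus of a projection in this way is in the spirit of the removal of singularities of Gromov and Eliashberg \cite{GE}. The connection between unimodular rows and zero-cycles with coefficients in $K$-theory comes from the work of van der Kallen and Fasel \cite{vdK2,Fas}. We show that every relation carried by a sufficiently good closed curve of pairs is realized by automorphisms. In section 6 we prove that such relations generate all the others.

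The bound $d\ge5$ ensures that a general map $X\to\A^{2d-2}$ has no triple points. We do not treat the dimensions $d\le4$.

\section{Preliminaries on pairs of points and $K$-theory.}

Throughout, $k$ is algebraically closed of characteristic zero, $X$ is a smooth irreducible affine variety of dimension $d\ge5$, and $n=2d+1$. All embeddings are closed. An automorphism of $\A^n$ is \textit{elementary} if it adds to one coordinate a polynomial in the others. We write $f\sim g$ if the embeddings $f$ and $g$ differ by a product of elementary automorphisms. Such products include the translations and $SL_n(k)$.

A set of negative dimension is empty. A \textit{general} function subject to linear constraints is a general member of a sufficiently large finite-dimensional affine space of such functions. We use Bertini's theorem and the usual count: if each member of a family of dimension $e$ imposes at least $j$ conditions on the parameters, then for general parameters the members satisfying these conditions form a family of dimension at most $e-j$.

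Let $X^{[2]}$ and $X^{[3]}$ be the Hilbert schemes of subschemes of length two and three. They are smooth of dimensions $2d$ and $3d$. The points of $X^{[2]}$ are called \textit{pairs}, and $\Delta\subset X^{[2]}$ is the divisor of nonreduced pairs. Two pairs \textit{overlap} if their supports meet. The subschemes of length three containing a given pair form a family of dimension $d$.

Let $L$ be the line bundle on $X^{[2]}$ with fibre $\Oc_P/k$ at $P$. A function $a\in\Oc(X)$ defines a section $\delta a$ of $L$. At a reduced pair $\{x,y\}$ it is $a(x)-a(y)$, once the points are ordered.

For $h=(h_1,\dots,h_r)\colon X\to\A^r$, let $Z(h)\subset X^{[2]}$ be the zero scheme of $\delta h_1,\dots,\delta h_r$. Let $T(h)\subset X^{[3]}$ be the set of subschemes contracted by $h$ to a point. Both are unchanged by automorphisms of $\A^r$. The map $h$ is an embedding if and only if it is finite and $Z(h)$ is empty.

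\begin{definition}
A closed subscheme $Z\subset X^{[2]}$ is \textit{embedded} if its universal family $\widetilde Z$ maps to $X$ by a closed embedding. In this case we put
\[
V(Z)=\{a\in\Oc(X)\mid \delta a|_Z=0\}.
\]
A map $h\colon X\to\A^r$ is \textit{simple} if it is finite and its fibres have length at most two.
\end{definition}

Let $Z$ be embedded. Then $Z$ is affine, because $\widetilde Z\to Z$ is finite and surjective. Hence every section of $L|_Z$ is of the form $\delta a$. The ring $\Oc(X)$ is finite over its subalgebra $V(Z)$, which is therefore finitely generated. The fibres of $X\to\Spec V(Z)$ are reduced points and the pairs belonging to $Z$.

\begin{lemma}\label{lem_simple}
If $h$ is simple, then $Z(h)$ is embedded and $V(Z(h))=k[h]$.
\end{lemma}
\begin{proof}
The map $\widetilde{Z(h)}\to X$ is proper, since $h$ is finite. We check that it is a monomorphism. The fibre of $h$ through an $R$-point of $X$ is the spectrum of an algebra $R\oplus I$, where the $R$-module $I$ is locally cyclic. A flat family of pairs in this fibre containing the given point is determined by an invertible quotient of $I$. Such a quotient can only be $I$ itself. Thus $Z(h)$ is embedded.

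Let $B$ be a localization of $k[h]$ at a maximal ideal, let $A$ be the corresponding localization of $\Oc(X)$, and let $\mathfrak c$ be the conductor. By Nakayama's lemma $A=B+Bw$ for some $w$. It follows that $A/\mathfrak c$ is free over $B/\mathfrak c$ with basis $1,w$, so it defines a morphism $\Spec B/\mathfrak c\to Z(h)$. If $\delta a$ vanishes on $Z(h)$, then $a\in B+\mathfrak c=B$.
\end{proof}

We write $Z_0(Y)$ for the group of zero-cycles on $Y$. Let $K$ be the function field of a curve, and let $\partial_p\colon K_2(K)\to k^\times$ be the tame symbol at a place $p$. If $\partial_p\alpha=1$, then $\alpha$ lies in $K_2(\Oc_p)$ and has a value $\alpha(p)\in K_2(k)$. If $v(p)=1$ and $u\in K^\times$ is arbitrary, then $\alpha=\{u,v\}$ satisfies $\partial_p\alpha=1$ and $\alpha(p)=0$. We recall four standard facts.

(1) \textit{Curves} \cite{Wei}: for a smooth affine curve $\Gamma$, the group $SK_1(\Gamma)$ is the cokernel of $\partial\colon K_2(k(\Gamma))\to Z_0(\Gamma)\otimes k^\times$. Up to a fixed sign, a matrix in $SL_2$ with first row $(\alpha,\beta)$, $\beta\ne0$, has class $\sum_p\ord_p(\beta)\,p\otimes\alpha(p)$.

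(2) \textit{Divisibility} \cite{BT}: $K_2(K)$ is divisible and $K_2(k)$ is uniquely divisible.

(3) \textit{Semilocal rings} \cite{vdK1,Wei}: $K_2$ of a semilocal $k$-algebra is presented by the bimultiplicative symbols of units and the Steinberg relations. For the semilocal ring of finitely many places of $K$ it is the common kernel of the tame symbols at these places.

(4) \textit{Reciprocity} \cite{Ros}: for an integral surface $W$ the composition of residue maps
\[
K_3^M(k(W))\to\bigoplus_{\text{curves }E\subset W}K_2(k(E))\to Z_0(W)\otimes k^\times
\]
is zero.

\begin{lemma}\label{lem_SL2}
Let $\Gamma$ be a smooth affine curve and let $\sigma\in SL_2(\Oc(\Gamma))$ be trivial in $SK_1(\Gamma)$. Then there is $\sigma(s)\in SL_2(\Oc(\Gamma)[s])$ with $\sigma(0)=1$ and $\sigma(1)=\sigma$.
\end{lemma}
\begin{proof}
By \cite{AHW}, naive and motivic homotopy classes of maps from a smooth affine scheme to $SL_r$ coincide. By \cite{Mor}, $SL_r$ is $\A^1$-connected, with $\pi_1^{\A^1}$ equal to $\mathbf K_2^{MW}$ for $r=2$ and to $\mathbf K_2^M$ for $r\ge3$. Stabilization induces the natural surjection between these sheaves, with kernel $\mathbf I^3$.

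Since $\Gamma$ is a curve, $[\Gamma,SL_r]_{\A^1}=H^1(\Gamma,\pi_1^{\A^1}SL_r)$. The sheaf $\mathbf I^3$ vanishes on $\Gamma$, because function fields of curves over $k$ are $C_1$. So stabilization is injective and $\sigma$ is naively null-homotopic. In a group, a chain of homotopies can be multiplied into a single one.
\end{proof}

\begin{lemma}\label{lem_rows}
Let $S=\Spec R$ be smooth and let $v(s)$ be a triple of sections generating the pullback of a line bundle from $S$ to $S\times\A^1$. Then $v(1)\in v(0)E_3(R)$.
\end{lemma}
\begin{proof}
We may assume that $S$ is connected. For a maximal ideal $\mathfrak m$, projective $R_{\mathfrak m}[s]$-modules are free \cite{Lin} and $SL_3(R_{\mathfrak m}[s])=E_3(R_{\mathfrak m}[s])$ \cite{Vor}. Hence $v(s)=v(0)\varepsilon(s)$ for some $c\notin\mathfrak m$ and $\varepsilon\in E_3(R_c[s])$.

By Suslin's dilation lemma \cite{Sus}, $\varepsilon(y)^{-1}\varepsilon(y+c^Nz)$ lies in $E_3(R[y,z])$ for large $N$. Thus $v(y+c^Nz)\in v(y)E_3(R)$ for all $y,z\in R$. The elements $c^N$ so obtained generate the unit ideal, so we can pass from $0$ to $1$ in finitely many such steps.
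\end{proof}

\section{The group $H(X)$ and the difference class.}

By a \textit{cycle} we mean an element of $Z_0(X^{[2]})\otimes k^\times$. A \textit{curve of pairs} is a smooth projective connected curve $\Gamma$ with a rational map to $X^{[2]}-\Delta$. At a place $p$ of $\Gamma$ the two points of the pair have limits in a compactification of $X$. We call $p$
\begin{itemize}
\item \textit{ordinary} if the limits form a reduced pair $P_p$ in $X$;
\item \textit{diagonal} if they are the same point of $X$;
\item \textit{half-infinite} if exactly one of them lies in $X$;
\item \textit{infinite} if neither of them lies in $X$.
\end{itemize}

\begin{definition}\label{def_H}
An element $\alpha\in K_2(k(\Gamma))$ is \textit{admissible} if $\partial_p\alpha=1$ at the diagonal and half-infinite places, and $\alpha(p)=0$ at the half-infinite places. The corresponding \textit{relation} is the cycle
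\[
\rho(\Gamma,\alpha)=\sum_{p\text{ ordinary}}P_p\otimes\partial_p\alpha.
\]
We define $H(X)$ as the quotient of $Z_0(X^{[2]}-\Delta)\otimes k^\times$ by the subgroup generated by all relations.
\end{definition}

A family $F\colon X\times B\to\A^n$ is \textit{proper} if the induced map $X\times B\to\A^n\times B$ is finite. It has a zero scheme $Z(F)\subset X^{[2]}\times B$.

\begin{lemma}\label{lem_extend}
Let $m\in\{1,2\}$ and let $B_0\subset\A^m$ be given by $e=\prod_j s_j(s_j-1)=0$. Every proper family over $B_0$ extends to a proper family $F$ over $\A^m$ with the following property. Outside $B_0$, the scheme $Z(F)$ is smooth of dimension $m-1$ and meets $\Delta\times\A^m$ in dimension at most $m-2$.
\end{lemma}
\begin{proof}
Let $\varphi$ be any extension. Each member $a$ of a finite set of generators of $\Oc(X)$ satisfies a monic equation over $k[\varphi,s]$ modulo $e$. Let $\psi$ be the list of the left-hand sides of these equations together with the products $ea$. Then $\psi$ vanishes over $B_0$, the map $(s,\varphi,\psi)$ is finite, and $\delta\psi$ generates $L$ outside $B_0$.

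Put $F=\varphi+A\psi$ for a general constant matrix $A$. The assertions about $Z(F)$ follow from Bertini's theorem. The points at infinity of the image of $(s,\varphi,\psi)$ form a set of dimension $d+m-1<n$. The linear space $s=\varphi+A\psi=0$ contains none of those with $\psi=0$, and each of the others imposes at least $n$ conditions on $A$. So it contains none at all, and $(s,F)$ is finite.
\end{proof}

In particular, any two embeddings $f,g$ are joined by a proper family $F$ over $\A^1$, with $F_0=f$ and $F_1=g$, such that $Z(F)$ is finite, reduced and disjoint from $\Delta\times\A^1$. We call such an $F$ a \textit{homotopy}.

\begin{definition}
The \textit{difference class} of $f$ and $g$ is
\[
D(f,g)=\sum_{(P,s)\in Z(F)}P\otimes\frac{s-1}{s}\in H(X).
\]
\end{definition}

\begin{proposition}\label{prop_D}
The class $D(f,g)$ does not depend on $F$, and $D(f,g)+D(g,g')=D(f,g')$. If $\gamma$ is an automorphism of $\A^n$ of Jacobian one, then $D(f,\gamma f)=0$.
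\end{proposition}
\begin{proof}
Consider the plane with coordinates $s,r$. Place a homotopy from $f$ to $g$ on the line $r=0$, one from $g$ to $g'$ on $s=1$, one from $f$ to $g'$ on $s=0$, and the constant family $g'$ on $r=1$. Extend to a family $F$ by Lemma~\ref{lem_extend}. Then $Z(F)$ is a smooth curve. It is transverse to the four lines, avoids their intersections, and meets $\Delta\times\A^2$ in finitely many points, none of them over these lines.

On the projective model of each component put
\[
\alpha=\Big\{\frac{s-1}{s},\frac{r-1}{r}\Big\}.
\]
At a pole $p$ of $s$ or $r$ one entry takes the value $1$, so $\partial_p\alpha=1$ and $\alpha(p)=0$. At any other place, if one point of the pair stays in $X$, then so does the other, because $F$ is proper. Such a place is therefore either infinite or a point of $Z(F)$. Hence $\alpha$ is admissible.

Up to sign, the sum of the resulting relations is the cycle of the third homotopy minus the cycles of the first two. Taking the second homotopy constant proves independence, and additivity follows.

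For the last claim, note that $\gamma$ is joined to the identity by a polynomial family of automorphisms. Indeed, this is clear for translations and for $SL_n(k)$, and if $\gamma(0)=0$, then $\gamma(sx)/s$ joins $\gamma$ to its linear part. Applying the family to $f$ gives a homotopy with empty zero scheme.
\end{proof}

\section{Transverse maps.}

This section collects the general position arguments.

\begin{definition}
A \textit{framed curve} is a smooth connected affine curve $C$ with morphisms $x,y\colon C\to X$ such that $x\sqcup y\colon C\sqcup C\to X$ is a closed embedding and $\omega_C\cong x^*\omega_X\otimes y^*\omega_X$.
\end{definition}

We regard a framed curve as an embedded subscheme of $X^{[2]}-\Delta$. Both $L|_C$ and the determinant of its normal bundle are trivial. All places outside $C$ are infinite. Thus the \textit{relations on $C$} are exactly the cycles on $C$ that vanish in $SK_1(C)$.

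A \textit{marking} is a reduced embedded subscheme $Z_0=C\cup N$, where $C$ is a framed curve or empty and $N$ is a finite set of reduced pairs. For $P\in Z_0$, the differentials of the sections $\delta a$ with $a\in V(Z_0)$ span the conormal space of $Z_0$ at $P$. This is clear at isolated points. At a point of $C$, the functions vanishing on $\widetilde Z_0$ give $2d-2$ dimensions, and a function restricting to a local parameter of $C$ on both copies gives the last one.

\begin{definition}
A map $h\colon X\to\A^r$ is \textit{transverse} if
\begin{itemize}
\item[(a)] $Z(h)$ is empty or smooth of pure dimension $2d-r$, and $\dim Z(h)\cap\Delta\le 2d-r-1$;
\item[(b)] $\dim T(h)\le 3d-2r$.
\end{itemize}
It is \textit{adapted} to a marking $Z_0$ if, in addition,
\begin{itemize}
\item[(c)] the pairs in $Z(h)-Z_0$ that meet $\widetilde Z_0$ form a set of dimension at most $\max(0,d+1-r)$.
\end{itemize}
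\end{definition}

Since $d\ge5$, a finite transverse map with $r\ge2d-2$ is simple. For $r\ge 2d$, condition (c) follows from (a).

\begin{lemma}\label{lem_drop}
Let $h=(h_1,\dots,h_{r-1},c)$ be transverse, where $2\le r\le n$. For general $q_i,q_i'\in k$, the map $b$ with components $b_i=h_i+q_ic^2+q_i'c$ is transverse. Moreover:
\begin{enumerate}
\item if $h$ is finite and $r>d$, then $b$ is finite;
\item if $h$ is adapted to $Z_0$ and $Z(h)\cap Z_0$ is finite, then the same holds for $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $Z(b,c)=Z(h)$, so $Z(b)$ is smooth of the right dimension wherever $\delta c=0$. Every pair with $\delta c\ne0$ imposes $r-1$ conditions on $q'$. The pairs meeting $\widetilde Z_0$ form a set of dimension at most $d+1$. Bertini's theorem now gives (a) and (2).

Let $T$ be a subscheme of length three contracted by $b$. If $c$ contracts $T$, then $T\in T(h)$. If $c$ embeds $T$, then $1,c,c^2$ is a basis of $\Oc_T$, and $T$ imposes $2(r-1)$ conditions. Otherwise $T$ contains a pair of $Z(h)$. Such $T$ form a family of dimension at most $3d-r$, and each imposes at least $r-1$ conditions. This proves (b).

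If $r>d$, there is a nonzero polynomial relation $\Phi(h_1,\dots,h_{r-1},c)=0$. Give the $h_i$ weight two and $c$ weight one, and substitute $h_i=b_i-q_ic^2-q_i'c$. The leading coefficient in $c$ is the value of the top weighted part of $\Phi$ at $(-q,1)$, which is a nonzero constant. So $c$ is integral over $k[b]$, and (1) follows.
\end{proof}

Let $h\colon X\to\A^{2d}$ be finite and transverse. Apply the lemma repeatedly and reverse the order of the coordinates, up to a sign. This changes $h$ by a product of elementary automorphisms and achieves the following:
\begin{itemize}
\item every tail $(h_j,\dots,h_{2d})$ is adapted to $Z_0$;
\item the map $(h_{d+1},\dots,h_{2d})$ is finite;
\item the set $Z(h_{2d})\cap Z_0$ is finite.
\end{itemize}
We then say that $h$ is \textit{prepared} for $Z_0$. The next lemma exchanges its coordinates for functions constant on the pairs of $Z_0$.

\begin{lemma}\label{lem_exchange}
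Suppose we are given a marking $Z_0=C\cup N$ and finitely many maps $h$ prepared for it. One can choose $y_1,\dots,y_{2d-1}\in V(Z_0)$ successively so that, for each given $h$, the maps
\[
w_i=(y_1,\dots,y_{i-1},h_{i+1},\dots,h_{2d}),\qquad 1\le i\le 2d,
\]
are finite and transverse. For $i<2d$, only finitely many pairs of $Z(w_i)$ meet $\widetilde Z_0$.

When choosing $y_i$, one may prescribe arbitrary nonzero values of $\delta y_i$ on a finite set $N_i$ of points of the curves $Z(w_i)$, provided that $N_i$ is embedded and no pair of $N_i$ meets $\widetilde Z_0$. The set and the values may depend on the earlier choices.
\end{lemma}
\begin{proof}
Fix a Noether normalization $\pi_1,\dots,\pi_d$ of $V(Z_0)$. For $i\le 2d-2$ we arrange inductively that all the tuples
\[
(y_1,\dots,y_i,h_j,\dots,h_{2d}),\qquad i+2\le j\le 2d+1,
\]
are adapted to $Z_0$. For $i=0$ this holds by assumption.

Choose a finite-dimensional space $U\subset V(Z_0)$ on which $\delta$ takes all possible values on $N_i$. We require $U$ to contain generators of $V(Z_0\cup N_i)$ and their pairwise products. Put $y_i=\pi_i^{M_i}+u$ if $i\le d$, and $y_i=u$ otherwise. Here $M_i$ is large, and $u\in U$ is general among the elements giving the prescribed values.

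Let $\tau=(y_1,\dots,y_{i-1},h_j,\dots,h_{2d})$ with $j\ge i+2$, and let $r\le2d-2$ be its length. We check that $(\tau,y_i)$ is adapted. The section $\delta y_i$ has no zeros on $N_i$ and moves without base points outside $Z_0\cup N_i$. This gives (c), and it gives (a) away from $Z_0$.

At a point of $Z_0\cap Z(\tau)$, the vanishing of the differential of $\delta y_i$ on $Z(\tau)$ imposes at least $2d-r-1$ conditions. This suffices if $r\le 2d-3$, because $\dim Z_0\le1$. If $r=2d-2$, then $\tau$ contains $h_{2d}$, so $Z_0\cap Z(\tau)$ is finite and one condition suffices.

Now let $T\in T(\tau)$. If $T$ contains no pair of $Z_0\cup N_i$, it embeds in $\Spec V(Z_0\cup N_i)$ and imposes two conditions. If it contains a pair of $N_i$, it is not contracted by $y_i$. If it contains a pair of $Z_0$, it imposes at least one condition. In this last case $T$ is the union of that pair and a pair of the kind counted in (c), and the latter determines $T$ up to finitely many choices. So the subschemes of this last kind contracted by $y_i$ form a set that is empty or of dimension at most $d-r$. Since $d-r\le3d-2(r+1)$, we get (b).

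Next we check finiteness. Fix generators $m_l$ of $\Oc(X)$ as a $k[\pi]$-module, and filter $\Oc(X)$ by the degrees of the coefficients. For $M_i$ large compared with $U$, the element $y_im_l-\pi_i^{M_i}m_l$ has degree less than $M_i$. By induction on the degree, the elements $\pi_1^{e_1}\cdots\pi_d^{e_d}m_l$ with $e_i<M_i$ generate $\Oc(X)$ over $k[y_1,\dots,y_d]$. Every $w_i$ contains either $y_1,\dots,y_d$ or $h_{d+1},\dots,h_{2d}$, so it is finite. The assertion about the pairs meeting $\widetilde Z_0$ follows from (c) and the finiteness of $Z(h_{2d})\cap Z_0$.

It remains to choose $y_{2d-1}$. The surface $S=Z(y_1,\dots,y_{2d-2})$ is smooth and embedded, and it contains $Z_0$ and $N_{2d-1}$. Its normal bundle is $L^{\oplus(2d-2)}$, so the normal bundle of $C$ in $S$ is trivial. Take a section of $L|_S$ that vanishes on $Z_0$, has nowhere zero differential along $C$, takes the prescribed values on $N_{2d-1}$, and is otherwise general. Its zero scheme is a smooth curve meeting $\Delta$ in a finite set. Write this section as $\delta y_{2d-1}$.
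\end{proof}

\section{Embeddings with a common projection.}

Let $h\colon X\to\A^{2d}$ be finite with $Z(h)$ finite, and let $(h,z)$ and $(h,z')$ be embeddings. Put
\[
\zeta(h;z,z')=\sum_{P\in Z(h)}\operatorname{length}_P Z(h)\cdot P\otimes\frac{\delta z'}{\delta z}(P).
\]

\begin{proposition}\label{prop_curve}
Let $w\colon X\to\A^{2d-1}$ be finite and transverse, and put $\Gamma=Z(w)$. Let $(w,a,z)$ and $(w,a,z')$ be embeddings with $Z(w,a)$ finite. If $\zeta(w,a;z,z')$ vanishes in $SK_1(\Gamma)$, then $(w,a,z)\sim(w,a,z')$.
\end{proposition}
\begin{proof}
On $\Gamma$, the columns $(\delta a,\delta z)^t$ and $(\delta a,\delta z')^t$ are split injections $L^{-1}\to\Oc^2$ with cokernel $L$. So some $\sigma\in SL_2(\Oc(\Gamma))$ takes the first to the second. Its first row $(\alpha,\beta)$ satisfies $(\alpha-1)\delta a+\beta\,\delta z=0$. Hence
\[
\alpha=1-\ell\,\delta z,\qquad\beta=\ell\,\delta a
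\]
for a section $\ell$ of $L^{-1}$.

On a component where $\ell=0$, the matrix $\sigma$ is elementary. On the other components, $\alpha=1$ at the zeros of $\ell$, and $\alpha=\delta z/\delta z'$ at the zeros of $\delta a$, where $\sigma$ is triangular. By fact (1) of section 2, the class of $\sigma$ there is $\pm\zeta(w,a;z,z')$. Thus $\sigma$ is trivial in $SK_1(\Gamma)$. Lemma~\ref{lem_SL2} now joins the two columns by a column generating $L$ over $\Gamma\times\A^1$.

By Lemma~\ref{lem_drop} we may assume that $w=(b,c)$ with $b\colon X\to\A^{2d-2}$ finite and transverse. Then $S=Z(b)$ is a smooth embedded surface, and $\Gamma\subset S$ is the zero scheme of $\delta c$. Lift the column to $S\times\A^1$, keeping its given values on $S$ at $0$ and $1$. Together with $\delta c$ it generates $L$. By Lemma~\ref{lem_rows}, the rows $(\delta c,\delta a,\delta z)$ and $(\delta c,\delta a,\delta z')$ on $S$ are related by elementary operations.

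Each such operation comes from an elementary automorphism. Indeed, let $(b,a_1,a_2,a_3)$ be an embedding and let $\lambda\in\Oc(S)$. Choose $a_1'$ with $\delta a_1'=\delta a_1+\lambda\,\delta a_2$ on $S$. The map $(b,a_2,a_3)$ is simple, so $a_1'-a_1\in k[b,a_2,a_3]$ by Lemma~\ref{lem_simple}. Finally, two triples with the same row on $S$ differ by elements of $k[b]$, again by Lemma~\ref{lem_simple}.
\end{proof}

Let $w$ and $\Gamma$ be as above and let $(w,a,z)$ be an embedding. By Lemma~\ref{lem_simple}, each of the following two operations is given by an elementary automorphism.
\begin{itemize}
\item[(A)] Replace $z$ by a function whose section on $\Gamma$ is $\delta z+\lambda\,\delta a$, with $\lambda\in\Oc(\Gamma)$. For general $\lambda$, the new section has simple zeros that avoid any given finite set.
\item[(B)] If $\delta z$ has simple zeros on $\Gamma$, replace $a$ by any function $y$ with $\delta y=\delta a$ at these zeros.
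\end{itemize}
Note that the values prescribed in (B) are nonzero.

\begin{lemma}\label{lem_step}
Let $f=(w,a,z)$ and $g=(w,a,z')$ be embeddings, with $w$ finite and transverse and $Z(w,a)$ finite. There is a finite set $N'\subset\Gamma-Z(w,a)$, which may be chosen to avoid any given finite set, with the following property.

Let $y$ be a function with $\delta y=\delta a$ on $N'$. Then $Z(w,y)$ is finite. If a cycle $\eta$ supported on $Z(w,y)$ equals $\zeta(w,a;z,z')$ in $SK_1(\Gamma)$, then
\[
f\sim(w,y,z_1),\qquad g\sim(w,y,z_1'),\qquad\zeta(w,y;z_1,z_1')=\eta
\]
for some $z_1,z_1'$.
\end{lemma}
\begin{proof}
Apply (A) to both embeddings; this does not change $\zeta(w,a;z,z')$. Let $N'$ consist of the zeros of $\delta z$ and $\delta z'$ together with a general point of each component of $\Gamma$. Then $Z(w,y)$ is finite, and (B) gives $f\sim(w,y,z)$ and $g\sim(w,y,z')$.

The function $\delta y/\delta a$ takes the value $1$ on $N'$. Hence, up to sign,
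\[
\partial\Big\{\frac{\delta z'}{\delta z},\frac{\delta y}{\delta a}\Big\}=\zeta(w,y;z,z')-\zeta(w,a;z,z').
\]
Since $k^\times$ is divisible, we can prescribe nonzero values of $\delta z_1'$ on $Z(w,y)$ so that $\zeta(w,y;z,z_1')=\eta$. Then $\zeta(w,y;z_1',z')$ vanishes in $SK_1(\Gamma)$, and Proposition~\ref{prop_curve} gives $g\sim(w,y,z_1')$. Take $z_1=z$.
\end{proof}

\begin{definition}
Embeddings $f$ and $g$ \textit{differ by the cycle} $\zeta$ if
\[
f\sim(h,z),\qquad g\sim(h,z'),\qquad\zeta=\zeta(h;z,z')
\]
for some finite transverse $h\colon X\to\A^{2d}$.
\end{definition}

In this situation $Z(h)$ is a reduced embedded set of reduced pairs. The homotopy $(h,(1-s)z+sz')$ identifies the points of $P\in Z(h)$ exactly when $(s-1)/s=(\delta z'/\delta z)(P)$. Therefore $D(f,g)$ is the class of $\zeta$. If $\zeta=0$, then $z'-z\in k[h]$ by Lemma~\ref{lem_simple}, and $f\sim g$.

\begin{lemma}\label{lem_match}
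Any two embeddings $f,g$ differ by some cycle. The map $h$ can be chosen so that $Z(h)$ contains a given reduced pair $P$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_drop} we may assume that the first $2d$ coordinates of $f$, and those of $g$, are prepared for $Z_0=\{P\}$. Apply Lemma~\ref{lem_exchange} to these two maps.

At step $i$, use (A) on both embeddings so that the zeros of their last coordinates on the respective curves $Z(w_i)$ are simple and overlap neither each other nor $P$. Let $N_i$ be the union of these two sets of zeros, and prescribe $\delta y_i$ as (B) requires. This replaces the $i$-th coordinate of both embeddings by $y_i$.

After $2d-1$ steps the embeddings share the map $w=w_{2d}$. Perform one more such step on the curve $Z(w)$, choosing $y$ so that $\delta y$ vanishes at $P$ and has only simple zeros, none of them on $\Delta$. Put $h=(w,y)$.
\end{proof}

\begin{proposition}\label{prop_relation}
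Suppose that $f$ and $g$ differ by $\zeta$. Let $C$ be a framed curve such that $C\cup\supp\zeta$ is embedded, and let $\rho$ be a relation on $C$. Then $f$ and $g$ differ by $\zeta+\rho$.
\end{proposition}
\begin{proof}
Prepare the common projection $h$ for $Z_0=C\cup\supp\zeta$. For $i=1,\dots,2d-1$, apply Lemma~\ref{lem_step} with $w=w_i$ and $a=h_i$, choosing $N'$ so that its pairs do not meet $\widetilde Z_0$. Take $y=y_i$ from Lemma~\ref{lem_exchange} with $N_i=N'$. All the functions $h_j$ and $y_j$ are constant on the pairs of $\supp\zeta$, so we may take $\eta=\zeta$ each time.

We arrive at embeddings with common projection $(w_{2d},h_{2d})$ and cycle $\zeta$. The smooth curve $\Gamma=Z(w_{2d})$ contains $C$ as a connected component, so $\rho$ vanishes in $SK_1(\Gamma)$.

Apply Lemma~\ref{lem_step} once more, with $\eta=\zeta+\rho$ and with $N'$ disjoint from $\supp\eta$. Choose $y$ so that $\delta y$ vanishes on $\supp\eta$ and has only simple zeros on $\Gamma$, none of them on $\Delta$. Then $(w_{2d},y)$ is finite and transverse.
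\end{proof}

\section{A moving lemma.}

We now show that framed curves carry enough relations. We use the following consequence of generic smoothness: for a quasi-finite morphism from a smooth variety, the locus where the differential has rank at most $j$ has dimension at most $j$.

\begin{lemma}\label{lem_through}
Let $P=\{x_0,y_0\}$ be a reduced pair and let $A\subset X$ be closed of dimension at most one. There is a framed curve $C$ through $P$ with $\widetilde C\cap A\subset P$.
\end{lemma}
\begin{proof}
Choose a finite map $\pi\colon X\to\A^d$ that is \'etale at $x_0$ and $y_0$, and general linear maps $a,b\colon\A^3\to\A^d$. Consider the threefold
\[
Y=\{(t,x,y)\in\A^3\times X\times X\mid \pi(x)=\pi(x_0)+at,\ \pi(y)=\pi(y_0)+bt\}.
\]
It is smooth where $t\ne0$ and at $o=(0,x_0,y_0)$. Both projections to $X$ are finite and are immersions at $o$. They agree at only finitely many points. Intersect $Y$ with two general hypersurfaces through $o$, and let $C$ be the component containing $o$.

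This curve is smooth, and apart from $o$ it avoids any given subset of dimension at most one. In particular it avoids the points where $x=y$, and $\widetilde C\cap A\subset P$.

The couples of distinct points of $Y-\{o\}$ whose pairs overlap form a set of dimension at most three. The tangent directions killed by $dx$ or $dy$ form a set of dimension at most two. Each of these imposes four conditions, and only finitely many points overlap $o$. Hence $C\sqcup C\to X$ is a closed embedding. Finally, $C$ is a component of a smooth complete intersection in $\A^3\times X\times X$, so it is framed by the adjunction formula.
\end{proof}

\begin{proposition}\label{prop_moving}
Every relation is a sum of relations on framed curves.
\end{proposition}
\begin{proof}
Consider a relation $\rho(\Gamma,\alpha)$.

\textbf{Reduction to symbols.}
Write $\alpha=2\beta$. The tame symbols of $\beta$ at the diagonal and half-infinite places are $\pm1$, and we make them trivial by adding a symbol $\{-1,g\}$. The values of $\beta$ at the half-infinite places are then killed by $2$, so they vanish. Thus $\beta$ is admissible. If the double cover of $\Gamma$ that orders the pairs is connected, the pullback of $\beta$ gives the relation $2\rho(\Gamma,\beta)=\rho(\Gamma,\alpha)$. We may therefore assume that the pairs are given by two rational maps $x,y$ from $\Gamma$ to $X$.

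Let $\Sigma$ and $\Sigma_\infty$ be the sets of half-infinite and of infinite places. Let $O$ be the semilocal ring of the diagonal and half-infinite places. Then $\alpha$ lies in the kernel of $K_2(O)\to K_2(k^\Sigma)$. Units and Steinberg relations lift from $k^\Sigma$ to $O$. By fact (3), this kernel is therefore generated by the symbols $\{u,v\}$ with $u,v\in O^\times$ and $v=1$ on $\Sigma$. We assume that $\alpha$ is such a symbol.

\textbf{A threefold containing the curve.}
Choose a smooth compactification $\overline X$ whose boundary is the support of a very ample effective divisor $H$. We require the limits at infinity of $x$ and $y$ at the places of $\Sigma$ to be smooth points of $H_{\rm red}$. Such a compactification is obtained from a projective closure by blowing up centres in the boundary.

Let $s_0$ be the section defining $H$ and let $s_1,\dots,s_d$ be general sections of $\Oc(H)$. Put $\pi=(s_1/s_0,\dots,s_d/s_0)\colon X\to\A^d$. This map is finite, it is \'etale on any finite set given in advance, and $\pi x\ne\pi y$.

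Put $\Gamma^+=\Gamma-\Sigma_\infty$. For general linear maps $a,b\colon\A^2\to\A^d$, consider the subscheme of $(\Gamma^+-\Sigma)\times\A^2\times X\times X$ formed by the points $(p,t,x',y')$ with
\begin{equation}\label{eq_Y}
\pi(x')=\pi(x(p))+at,\qquad\pi(y')=\pi(y(p))+bt.
\end{equation}
It contains the curve $(p,0,x(p),y(p))$, and it is \'etale over $\Gamma^+\times\A^2$ at the generic point of this curve. Let $Y$ be the normalization of $\Gamma^+\times\A^2$ in the function field of the component containing the curve. The curve extends to a section over $\Gamma^+\times0$, which we identify with $\Gamma^+$. We need three properties of $Y$.

(i) \textit{$Y$ is smooth at the points of the section over $\Sigma$.} Let $p\in\Sigma$, and suppose for instance that $y$ leaves $X$ at $p$. At its limit there are formal coordinates $z,w_2,\dots,w_d$ on $\overline X$ in which $\pi=z^{-m}(1,w_2,\dots,w_d)$. The second equation of \eqref{eq_Y} has the solution
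\[
z'=z\big(1+z^m(bt)_1\big)^{-1/m},\qquad w_j'=\frac{w_j+z^m(bt)_j}{1+z^m(bt)_1}
\]
in $\widehat\Oc_p[[t]]$, and this solution equals $y$ at $t=0$. The first equation has a solution equal to $x$ at $t=0$, because $\pi$ is \'etale at $x(p)$. So, after completion, the normal finite cover $Y$ has a section containing our curve. Hence $Y$ is \'etale over $\Gamma^+\times\A^2$ at this point.

(ii) \textit{The scheme \eqref{eq_Y} is smooth where $t\ne0$, and $x'=y'$ only at finitely many points.} The first assertion is Bertini's theorem. For the second, a general plane in $\A^d$ contains no nonzero vector of the form $\pi(x(p))-\pi(y(p))$. So $x'=y'$ forces $t=0$ and $\pi(x(p))=\pi(y(p))$.

(iii) \textit{Let $E\subset Y$ be a closed curve missing the fibres over $\Sigma$. At each place of $E$ with no centre in $Y$, both $x'$ and $y'$ leave $X$.} At such a place, either $p$ tends to $\Sigma_\infty$ or $t$ has a pole. If $\pi x$ has a pole, then so does $\pi x+at$, since the plane $a(\A^2)$ contains no asymptotic direction of $\pi x$. If $\pi x$ has no pole, then $t$ has one, and again so does $\pi x+at$. The same argument applies to $y'$.

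\textbf{A surface containing the curve.}
If $\Sigma_\infty\ne\varnothing$, put $\Gamma_0=\Gamma^+$. Otherwise put $\Gamma_0=\Gamma-\{q\}$, where $q$ is an ordinary place with $\pi(x(q))\ne\pi(y(q))$. The part $Y_0$ of $Y$ over $\Gamma_0$ is affine.

Choose general functions $F_1,F_2$ on $Y_0$ vanishing on $\Gamma_0$, and a general regular $1$-form $\omega$ on $\Gamma_0$. Let $W$ be the component of $\{F_1=0\}$ containing $\Gamma_0$. The function $F_2$ vanishes on $W$ to order one along $\Gamma_0$. Let $\Gamma'$ be the union of the other components of its zero set.

By (i), the functions $F_1,F_2$ generate the ideal of $\Gamma_0$ near $\Sigma$. Let $Q$ be the finite set of places $p\in\Gamma_0-\Sigma$ at which at least one of the following fails:
\begin{itemize}
\item $\pi$ is \'etale at $x(p)$ and $y(p)$;
\item $F_1,F_2$ generate the ideal of $\Gamma_0$ near $p$;
\item $dx'$ and $dy'$ are nonzero on $T_pW$;
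\item $\omega(p)\ne0$.
\end{itemize}
The choices can be made so that $Q$ avoids any given finite set. Let $B\subset Y$ be the union of the fibres over $\Sigma\cup Q$. Let $\mathfrak a\subset\Oc(\Gamma_0)$ be the ideal of the scheme $\Gamma_0\cap(\Gamma'\cup B)$. This scheme is supported on $\Sigma\cup Q$ and is reduced at $\Sigma$.

Carry out the whole construction twice, obtaining disjoint sets $Q_1,Q_2$ that avoid the diagonal places and the zeros and poles of $u$ and $v$. By the Chinese remainder theorem, $v=v_1v_2$ with $v_j\in O^\times$ and $v_j\equiv1$ modulo $\mathfrak a_j$. Treating the two factors separately, we may assume that $v\equiv1$ modulo $\mathfrak a$ and that $u$ is a unit on $Q$.

By bimultiplicativity we may further assume that $u$ and $v$ are regular on $\Gamma_0$ and have simple zeros, all at ordinary places outside $Q$. If $\Sigma_\infty\ne\varnothing$, we may also assume that no two zeros of $u$ give overlapping pairs, and likewise for $v$.

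Let us justify this for $v$; the argument for $u$ is the same. All auxiliary functions are taken congruent to $1$ modulo $\mathfrak a$. First cancel the zeros and poles of $v$ one at a time, using general regular functions with one prescribed zero. Then clear the new poles using a general regular function vanishing at them. When $\Sigma_\infty\ne\varnothing$, the maps $x$ and $y$ are nonconstant, so each place overlaps only finitely many others. Overlapping couples of places thus form a set of dimension at most one, and each imposes two conditions. So the new zeros introduced at each stage overlap neither one another nor the earlier zeros.

\textbf{Reciprocity.}
Extend $u$ to a general function $\tilde u$ on $Y_0$ equal to the constant $u(p)$ on the fibre over each $p\in\Sigma\cup Q$. Extend $v$ to a general function $\tilde v$ equal to $1$ on $\Gamma'\cup B$; this is possible because $v\equiv1$ modulo $\mathfrak a$. The zero curves of $\tilde u$ and $\tilde v$ on $W$ miss $B$. They also miss the finitely many points where $x'=y'$.

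Let $\overline W$ be the closure of $W$ in $Y$. Apply fact (4) to the symbol $\{F_2,\tilde u,\tilde v\}$ on $\overline W-B$. Its residue along the section is $\{u,v\}$, up to sign, and its residue along $\Gamma'$ vanishes. The other residues lie on the closures of the zero curves of $\tilde u$ and $\tilde v$ and, when $\Sigma_\infty=\varnothing$, on the fibre over $q$.

On each of these other curves, the places with a centre in $Y$ are ordinary, and the remaining places are infinite by (iii). Moreover, $\{u,v\}$ has trivial tame symbols on $\Sigma\cup Q$ and at the diagonal places. Pushing forward by $(x',y')$, we find that $\rho(\Gamma,\{u,v\})$ is a sum of relations on these curves.

If one of these curves has no infinite place, then $x'$ and $y'$ are constant on it, and its relation is zero by Weil reciprocity. Thus the case $\Sigma_\infty=\varnothing$ reduces to the case $\Sigma_\infty\ne\varnothing$.

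\textbf{The new curves are framed.}
Assume that $\Sigma_\infty\ne\varnothing$, so that $Y=Y_0$. Let $E$ be the zero scheme of $\tilde u$ or of $\tilde v$ on $W$. Its base points are the zeros of $u$ or of $v$, respectively. The maps $x',y'$ are quasi-finite on $Y-B$, since $\pi x$ and $\pi y$ are nonconstant modulo the planes $a(\A^2)$ and $b(\A^2)$.

The surface $W-B$ has only finitely many singular points, finitely many points where $dx'$ or $dy'$ vanishes, and finitely many points with $t=0$ outside $\Gamma_0$. None of these is a base point, so $E$ avoids them and is smooth.

The tangent directions of $W-B$ killed by $dx'$ or $dy'$ form a set of dimension at most one. Away from the base points, each of them either cannot be tangent to $E$ or imposes two conditions. At a base point the tangent direction of $E$ is general. Hence $x'$ and $y'$ are immersions on $E$.

The couples of distinct overlapping points of $Y-B$ form a set of dimension at most three, with quasi-finite projections. Since $F_1$ is general, those contained in $W$ form a set of dimension at most one. A couple involving no base point either cannot lie on $E$ or imposes two conditions. A base point overlaps only finitely many other points, and none of them is a base point. So $E$ contains no overlapping couple.

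By (iii), the maps $x',y'$ are finite on $E$. Therefore $E\sqcup E\to X$ is a closed embedding.

Finally, near $E$ the variety $Y$ coincides with the scheme \eqref{eq_Y}, which is cut out by $2d$ global equations. The curve $E$ is cut out by two more. Adjunction and the form $\omega$ give $\omega_E\cong x'^*\omega_X\otimes y'^*\omega_X$. So the components of $E$ are framed curves.
\end{proof}

\section{Classification of embeddings.}

\begin{theorem}\label{thm_main}
For embeddings $f,g\colon X\to\A^{2d+1}$ the following are equivalent:
\begin{enumerate}
\item $f\sim g$;
\item $g=\gamma f$ for an automorphism $\gamma$ of Jacobian one;
\item $D(f,g)=0$.
\end{enumerate}
For a fixed $f$, every element of $H(X)$ is of the form $D(f,g)$.
\end{theorem}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop_D}.

Assume (3). By Lemma~\ref{lem_match}, $f$ and $g$ differ by a cycle $\zeta$, and its class in $H(X)$ is zero. By Proposition~\ref{prop_moving}, $\zeta=\rho_1+\dots+\rho_m$, where $\rho_j$ is a relation on a framed curve $C_j$. We cannot yet apply Proposition~\ref{prop_relation}, because the supports of these cycles may overlap.

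Let $\mathcal P$ be the union of the supports of the $\rho_j$. Using Lemma~\ref{lem_through}, choose successively a framed curve $C_P$ through each $P\in\mathcal P$. We require $\widetilde C_P$ to meet the pairs of $\mathcal P$, the curves $\widetilde C_j$, and the curves chosen earlier only inside $P$. Then a pair in $C_P-\{P\}$ overlaps no pair of $\mathcal P$, of any $C_j$, or of any $C_{P'}$ with $P'\ne P$.

Every term $P\otimes\lambda$ is equivalent in $SK_1(C_P)$ to a cycle on $C_P-\{P\}$, as one sees from the symbol of $\lambda$ and a function with a simple zero at $P$. Fix such a replacement for each $P$ and $\lambda$, taking zero when $\lambda=1$. For a cycle $\eta$ supported on $\mathcal P$, let $\eta^\flat$ be the result of replacing all of its terms.

The pairs of $\supp\zeta$ do not overlap. So Proposition~\ref{prop_relation}, applied to the curves $C_P$ one at a time, shows that $f$ and $g$ differ by $\zeta^\flat$.

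Now suppose that they differ by $\eta^\flat$. The pairs of $\supp\rho_j$ do not overlap either, since they lie on $C_j$. By the same proposition we can restore the terms of $\eta$ at these pairs one at a time, subtract $\rho_j$, and replace the terms again. Hence $f$ and $g$ differ by $(\eta-\rho_j)^\flat$. After $m$ such steps they differ by the zero cycle, and $f\sim g$.

For the last assertion, by additivity it suffices to realize a generator $P\otimes\lambda$ starting from an arbitrary $f$. By Lemma~\ref{lem_match}, $f\sim(h,z)$ with $h$ finite and transverse and $P\in Z(h)$. Choose $z'$ with $\delta z'=\lambda\,\delta z$ at $P$ and $\delta z'=\delta z$ at the other points of $Z(h)$. Then $g=(h,z')$ is an embedding and $D(f,g)=P\otimes\lambda$.
\end{proof}

Let $\mu_\lambda$ multiply the last coordinate of $\A^n$ by $\lambda$. Composing a homotopy with $\mu_\lambda$ does not change its zero scheme, so $D(\mu_\lambda f,\mu_\lambda g)=D(f,g)$. By additivity,
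\[
\nu(\lambda)=D(f,\mu_\lambda f)
\]
is independent of $f$ and defines a homomorphism $k^\times\to H(X)$. If $f=(h,z)$ with $h$ finite and transverse, then $\nu(\lambda)=\sum_{P\in Z(h)}P\otimes\lambda$.

\begin{cor}\label{cor_full}
Fix an embedding $f$. The map $g\mapsto D(f,g)$ induces a bijection
\[
\{\text{embeddings }X\to\A^{2d+1}\}\big/\operatorname{Aut}(\A^{2d+1})\xrightarrow{\ \simeq\ }H(X)/\nu(k^\times).
\]
Two embeddings that differ by an automorphism also differ by a tame automorphism.
\end{cor}
\begin{proof}
Every automorphism is the product of an automorphism of Jacobian one and some $\mu_\lambda$. Apply Theorem~\ref{thm_main} to $\mu_\lambda f$ and $g$, and use the additivity of $D$.
\end{proof}

\begin{cor}
Let $f\colon X\to\A^{2d+1}$ be an embedding. An automorphism $\varphi$ of $X$ extends to $\A^{2d+1}$ if and only if $D(f,f\varphi)\in\nu(k^\times)$. In this case it has a tame extension.
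\end{cor}
\begin{proof}
Apply Corollary~\ref{cor_full} to $g=f\varphi$.
\end{proof}

\begin{rem}
The formulas $\{x,y\}\otimes\lambda\mapsto(x+y)\otimes\lambda$ and $\{x,y\}\otimes\lambda\mapsto((x,y)+(y,x))\otimes\lambda$ take relations to sums of tame symbols. They define homomorphisms
\[
H(X)\to CH^{d+1}(X,1),\qquad H(X)\to CH^{2d+1}(X\times X,1).
\]
The first one is surjective, because $2x=(x+y)+(x+y')-(y+y')$ and $k^\times$ is divisible.
\end{rem}

\begin{rem}
By Lemma~\ref{lem_through}, the group $H(X)$ is generated by the images of the groups $SK_1(C)$ for framed curves $C$. A conjecture of Bloch \cite{Bl} predicts that $SK_1$ vanishes for every smooth affine curve over $\overline{\mathbb Q}$. If it holds, then by Theorem~\ref{thm_main} every smooth irreducible affine variety of dimension $d\ge5$ over $\overline{\mathbb Q}$ has a unique embedding in $\A^{2d+1}$ up to automorphism. By \cite{Fed}, this is false over $\mathbb C$.
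\end{rem}

\end{document}
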